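# Reed–Muller and multiplicity codes on arbitrary grids are list decodable up to their distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in characteristic zero or larger than the degree $d$, every $m$-variate multiplicity code on every grid is list decodable to within $\varepsilon$ of its designed distance, with list size $(2md)^{O_\varepsilon(1)}$. This holds for every multiplicity, so it includes Reed–Muller codes. For Reed–Muller codes we also find the list in time polynomial in the block length and the field size, with an exponent independent of $m$. Efficient decoding on general grids was open even at the Johnson radius.

## 1. Introduction

Let $F$ be a field and $S=S_1\times\dots\times S_m\subseteq F^m$ a grid with $|S_i|=s$. Put $n=s^m$. The *multiplicity code* of order $r$ and degree $d$, where $1\le d<rs$, encodes a polynomial of total degree at most $d$ by its Hasse derivatives of order less than $r$ at all points of $S$ [KSY]. For $r=1$ it is the Reed–Muller code on $S$. Camps Moreno et al. [CM] determined the dimensions and duals of these codes, motivated by their role in list decoding and local decoding. We study how far they can be list decoded.

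Put $\delta=d/(rs)$. The relative distance is at least $1-\delta$, with equality for $r=1$. A *received word* $w$ assigns to each $a\in S$ a polynomial $w_a$ of degree less than $r$. We say that $f$ *agrees at* $a$ if $f-w_a$ vanishes to order at least $r$ at $a$. Fix $\varepsilon>0$ and let
$$\mathcal L=\{f:\ \deg f\le d,\ f\text{ agrees on at least a fraction }\delta+\varepsilon\text{ of }S\}.$$

**Theorem 1.** If $\operatorname{char}F=0$ or $\operatorname{char}F>d$, then $|\mathcal L|\le(2md)^{C}$, where $C$ depends only on $\varepsilon$.

**Theorem 2.** Let $r=1$ and let $F=\mathbb F_q$ have characteristic greater than $d$. A randomized algorithm outputs $\mathcal L$ with probability at least $2/3$ in time $(nq)^{O_\varepsilon(1)}$.

**Corollary 3.** If moreover $S=\mathbb F_q^m$, then $|\mathcal L|\le(2d)^{O_\varepsilon(1)}$, independently of $m$ and $q$.

**Theorem 4.** Let $r=1$ and let $F=\mathbb F_q$ have any characteristic. All polynomials of degree at most $d$ with agreement at least $\sqrt\delta+\varepsilon$ can be found in time $(nq)^{O_\varepsilon(1)}$.

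### Previous results

- **One variable.** Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] list decoded Reed–Solomon codes ($m=r=1$) over prime fields up to capacity. See also [J, HKS].
- **Large multiplicity.** Bhandari, Harsha, Kumar and Sudan [BHKS] reached radius $1-\delta-\varepsilon$ on grids, with constant list size, when $m$ is constant and $r\ge r_0(m,\varepsilon)$. Their assumption on the characteristic is the same as ours. They left small $r$, and in particular $r=1$, open.
- **Reed–Muller codes on grids.** Kim and Kopparty [KK] decoded up to half the distance and asked for an algorithm reaching the Johnson radius $1-\sqrt\delta$. Pellikaan and Wu [PW] had one for $S=\mathbb F_q^m$. Theorem 4 answers this question, and Theorem 2 goes on to the distance.
- **List size on $\mathbb F_p^m$.** Bhowmick and Lovett [BL] bounded the list size by a function of $p,d,\varepsilon$, using regularity lemmas. For $d<p$, Corollary 3 makes the bound polynomial in $d$.

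The radius in Theorem 1 is best possible, since lists can be superpolynomial at radius $1-\delta$ [BHKS]. In fixed characteristic they can be superpolynomial just beyond the Johnson radius [AGG, Z]. Over prime fields, a power of $d$ whose exponent grows as $\varepsilon\to0$ is necessary [AGG].

Our exponents are very large. The algorithms are for $r=1$ only, and they are polynomial in $q$ rather than $\log q$. We do not know whether the dependence on $m$ in Theorem 1 is needed.

### Outline

A general grid has only axis-parallel lines, and most of them may carry too many errors to decode. Section 3 shows that the whole list nevertheless satisfies one ordinary differential equation of bounded complexity in each variable. This uses the hidden-derivative count of [BCPZZ], together with the idea from [KK] that good lines lower the effective degree on the others.

These equations alone allow exponentially many parameters in $m$. Section 4 handles a whole block of variables in one step, provided the agreement barely depends on that block. The $m$ variables split into $O_\varepsilon(1)$ such blocks and $O_\varepsilon(1)$ single variables. Both sections use determinants in the style of Bombieri and Pila [BP]. Section 5 gives the algorithms.

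### Conventions

From Section 3 on, constants depend only on $\varepsilon$. We assume $\delta+\varepsilon\le1$. Logarithms are natural. We use the multiplicity Schwartz–Zippel lemma [DKSS]: for a nonzero polynomial $\Delta$ in any number of variables, and a uniform point $a$ of a product of sets of size $s$,
$$\mathbb E_a\operatorname{mult}_a\Delta\le(\deg\Delta)/s.\tag{SZ}$$
Thus two distinct polynomials of degree at most $d$ both agree on at most a fraction $\delta$ of $S$. In particular $\mathcal L$ is finite.

## 2. Differential polynomials

For a set $Z$ of vectors over a field, let $H_Z(B)$ be the dimension of the space of functions on $Z$ given by polynomials of degree at most $B$. This number is unchanged by field extension and does not increase under linear maps. It is subadditive under unions, and submultiplicative under Cartesian products and sumsets.

Let $(K,\partial)$ be a differential field. Extend $\partial$ to $K[Y_0,Y_1,\dots]$ by $\partial Y_j=Y_{j+1}$, and write $Q[g]=Q(g,\partial g,\dots)$. We say $Q$ has *complexity* at most $c$ if it has degree at most $c$ and involves only $Y_0,\dots,Y_c$. The *$R$-jet* of $g$ is $(g,\dots,\partial^Rg)$. For monomials $\nu$, define $Q^{(\nu)}$ by $Q(Y+U)=\sum_\nu Q^{(\nu)}(Y)\nu(U)$.

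**Lemma 2.1.** For every $c$ there is $c'$ with the following property. Let $Q\ne0$ have complexity at most $c$, let $\operatorname{char}K$ be $0$ or greater than $\deg Q$, and let $R,B\ge1$. Then $H_Z(B)\le(2RB)^{c'}$ in both of these cases.

(a) $Z$ is the set of $R$-jets of the solutions $g\in K$ of $Q[g]=0$.

(b) The characteristic is $0$ or greater than $k=(3RB)^c$, and $Z$ consists of the vectors $(g_0,\dots,g_R)$, where $g=(g_j)_{j\ge0}$ is a common zero of $Q,\partial Q,\dots,\partial^kQ$ in a fixed extension field of $K$.

*Proof.* Put $Q_0=Q$. While $Q_i$ is nonconstant, let $Q_{i+1}$ be its partial derivative with respect to its highest variable. The chain ends at a nonzero $Q_l\in K$ with $l\le c$.

Fix $i<l$. Let $Y_\rho$ be the highest variable of $Q_i$, and put $G=Q_{i+1}$. Then $\partial Q_i-GY_{\rho+1}$ involves only $Y_0,\dots,Y_\rho$. Repeatedly differentiating and multiplying by $G^2$ gives
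$$G^{2j-1}Y_{\rho+j}\equiv P_j(Y_0,\dots,Y_\rho)\pmod{\partial Q_i,\dots,\partial^jQ_i},\qquad\deg P_j\le2jc.$$
So for $P$ of degree at most $B$ in $Y_0,\dots,Y_R$, the product $G^{2RB}P$ reduces, linearly in $P$, to a polynomial of degree at most $3RBc$ in $Y_0,\dots,Y_\rho$. Intersect the kernels of these reductions over $i$. We get a space of codimension at most $c(3RBc+1)^{c+1}$ whose elements $P$ satisfy
$$Q_{i+1}^{2RB}P\in(\partial Q_i,\dots,\partial^RQ_i)\qquad(i<l).\tag{1}$$
It suffices to show that such $P$ vanish on $Z$.

(a) Some $i$ has $Q_i[g]=0\ne Q_{i+1}[g]$. Then (1) gives $P[g]=0$.

(b) Suppose $P(g)\ne0$. Let $o_i$ be the least $o$ with $(\partial^oQ_i)(g)\ne0$, so $o_l=0$. By the Leibniz rule, the derivative of order $2RBo_{i+1}$ of $Q_{i+1}^{2RB}P$ at $g$ is a multinomial coefficient times a nonzero element. Descending induction and (1) give $o_i\le2RBo_{i+1}+R\le(3RB)^{l-i}$; the multinomial coefficients that occur are nonzero by the assumption on the characteristic. Hence $o_0\le k$, a contradiction. ∎

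The next lemma is the hidden-derivative count of [BCPZZ]. We add the tail bound (i) and uniformity in $\rho$.

**Lemma 2.2.** Let $0<\eta<1/2$ and $c\ge1$. There are positive integers $R,M,B$ with $(1-\eta)B\le M\le B$, and a set $\mathcal M$ of $N$ monomials of degree at most $B$ in $Y_0,\dots,Y_R$, closed under taking divisors, with the following properties. Write $v=(\mu)_{\mu\in\mathcal M}$.

(i) At most $\eta N/(2RB)^c$ members of $\mathcal M$ have degree less than $M$.

(ii) Let $K_0$ be a field of characteristic $0$ or greater than $R$. Let $a\in K_0$, $W\in K_0[x]$, $\rho\ge1$ and $\partial=d/dx$. The vectors $v[g]$ with $g\equiv W\bmod(x-a)^\rho$ generate a submodule of $(K_0[x]/(x-a)^{\rho M})^N$ of $K_0$-dimension at most $\eta\rho MN$.

*Proof.* Take $R$ large and set
$$\gamma=\frac\eta3,\quad M=R^3,\quad B=\lfloor(1+\eta)M\rfloor,\quad\Lambda=\frac{(1+\gamma)RM}{\sum_{j=1}^R1/j},\quad V=\frac{\Lambda^R}{(R!)^2}.$$
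Let $\mathcal M$ consist of the monomials $Y_0^b\prod_{j\ge1}Y_j^{u_j}$ with
$$b\le\gamma M,\qquad\sum ju_j\le\Lambda,\qquad\sum u_j\le(1+2\gamma)M.$$
The real simplex $\{u\ge0:\sum ju_j\le\Lambda\}$ has volume $V$, and the mean of $\sum u_j$ on it is less than $(1+\gamma)M$. Markov's inequality and rounding down give $N\ge\gamma^2MV/2$.

For positive weights $\omega_j$, comparison with unit cubes shows that at most $(z+\sum\omega_j)^R/(R!\prod\omega_j)$ points $u\in\mathbb N^R$ satisfy $\sum\omega_ju_j\le z$. So for fixed integers $i,l\ge0$,
$$\#\Big\{u:\sum(j+i)u_j\le\Lambda+lM\Big\}\le\frac{V e^{R(lM+R^2+iR)/\Lambda}}{\binom{R+i}{i}}=O\big(R^{l/(1+\gamma)-i}\big)V.\tag{2}$$
The exponent vector $u$ of any member of degree less than $M$ is counted by (2) with $i=l$. Since $(2RB)^c=O(R^{4c})$, a large fixed $l$ proves (i).

For (ii), first let $\rho=1$ and $T=x-a$. Taylor's formula gives
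$$g=W(a)-\sum_{j=1}^R(-T)^j\,\partial^jg/j!+T^{R+1}E,\qquad E\in K_0[x].$$
Substitute this for $Y_0$. Modulo $T^M$, each $\mu[g]$ becomes a combination of products $E^b\prod(\partial^jg)^{u_j}$ with $b\le M/R$ and $\sum ju_j\le\Lambda+M$. The coefficients lie in $K_0[x]$ and do not depend on $g$. By (2) there are $O(R^{1/(1+\gamma)-1}MV)\le\eta N$ such products. So all $v[g]$ lie in a module with at most $\eta N$ generators.

For general $\rho$, put $\pi=\prod_{i=1}^\rho(x-\tau_i)$ with indeterminates $\tau_i$. Consider the vectors $x^jv[W+\pi h]\bmod\pi^M$, for $j\ge0$ and $h\in K_0[x]$. By the Chinese remainder theorem and the case $\rho=1$, they have rank at most $\eta\rho MN$ over $K_0(\tau)$. Their coefficients are polynomials in $\tau$, so setting every $\tau_i=a$ does not increase the rank. ∎

We record three consequences.

*Agreement.* If $A$ of the polynomials $g_1,\dots,g_N$ are congruent to $W$ modulo $(x-a)^\rho$, then
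$$\operatorname{ord}_a\det(v[g_1],\dots,v[g_N])\ge\rho M(A-\eta N).\tag{3}$$
Indeed, by (ii) the cokernel of this matrix modulo $(x-a)^{\rho M}$ has at least that dimension.

*Points near a small set.* Suppose $H_Z(B)\le(2RB)^c$. By (i), the vectors $v^{(\nu)}(P)$ with $P\in Z$ and $\deg\nu<M$ span a space $V_Z$ of dimension at most $\eta N$. For $P\in Z$,
$$v(P+U)=\sum_{\deg\nu<M}v^{(\nu)}(P)\nu(U)+\sum_{\deg\nu\ge M}v^{(\nu)}(P)\nu(U),\tag{4}$$
and the first sum lies in $V_Z$. Let $\operatorname{ord}$ be a valuation. Suppose the entries of $P_i\in Z$ have order at least $0$, and those of $U_i$ have order at least $j_i$, where $0\le j_i\le j$. Then
$$\operatorname{ord}\det\big(v(P_i+U_i)\big)_{i\le N}\ge M\Big(\sum_ij_i-\eta jN\Big).\tag{5}$$
To see this, expand the determinant using (4). A nonzero term uses the first sum in at most $\eta N$ columns.

*The same at infinity.* Work in $K_0((1/x))$ with $\operatorname{ord}=-\deg$. Suppose the entries of $P_i\in Z$ have degree at most $d$, and those of $U_i$ have degree at most $e$, where $0\le e\le d$. Scaling by $x^{-d}$ and applying (5) gives
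$$\deg\det\big(v(P_i+U_i)\big)\le dBN-(1-\eta)(d-e)MN\le BN(e+2\eta d).\tag{6}$$

Call $Q$ *normalized* if it is nonconstant and some monomial of top degree has coefficient $1$. Approximate solutions of a normalized equation lie near a small set.

**Lemma 2.3.** For every $c$ there is $c'$ with the following property. Let $Q$ be normalized of complexity at most $c$ over $(K_0(x),d/dx)$. Let $e\ge0$ and $R,B\ge1$ be integers, and let the characteristic be $0$ or greater than $(3RB)^c$. There is $Z\subseteq K_0((1/x))^{R+1}$ with $H_Z(B)\le(2RB)^{c'}$ such that, whenever $g\in K_0[x]$ and $\deg_xQ[g]<e\deg Q$, the $R$-jet of $g$ differs from a point of $Z$ by a vector with entries of degree at most $e$.

*Proof.* Let $Z$ be the union of the sets of Lemma 2.1(b) for the nonzero $Q^{(\nu)}$.

Substitute $Y_j=\partial^jg+x^eU_j$ and write $Q=\sum c_\nu\nu(U)$. Choose $\nu$ with $\deg_xc_\nu$ maximal and, subject to this, with $\deg\nu$ maximal. Some coefficient equals $x^{e\deg Q}$ and the constant term is $Q[g]$, so $\nu\ne1$. Obtain $\nu'$ by dividing $\nu$ by one of its variables, and put
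$$\Phi=x^{e\deg\nu'}Q^{(\nu')}/c_\nu.$$
As a polynomial in $U$, it has coefficients in $K_0[[1/x]]$. By the choice of $\nu$, its reduction modulo $1/x$ has degree exactly one, say $\lambda+\sum\lambda_jU_j$.

We have $\partial U_j=U_{j+1}-(e/x)U_j$, and $\partial$ maps $K_0[[1/x]]$ into its maximal ideal. So $\partial^i\Phi$ reduces to $\sum\lambda_jU_{j+i}$ for $i\ge1$. The reductions of $\Phi,\dots,\partial^k\Phi$, where $k=(3RB)^c$, are therefore affine functions with independent linear parts. Hensel's lemma gives a common zero with all $U_j\in K_0[[1/x]]$. The corresponding sequence $Y$ is a zero of $Q^{(\nu')},\dots,\partial^kQ^{(\nu')}$, and it gives the required point. ∎

## 3. One differential equation in each variable

**Proposition 3.1.** Under the hypothesis of Theorem 1, for each $i$ there is a nonzero $Q$ of constant complexity over $(F(x_1,\dots,x_m),\partial/\partial x_i)$ with $Q[f]=0$ for all $f\in\mathcal L$. In characteristic $p>0$, its degree is less than $p$.

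*Proof.* Take $i=1$. Write $x=x_1$, $y=(x_2,\dots,x_m)$ and $S'=S_2\times\dots\times S_m$.

*Large $r$.* Here a Wronskian suffices, as in [GK, BHKS]. Let $k=\lceil4/\varepsilon\rceil$ and suppose $r\ge4k/\varepsilon$. Take the determinant with columns $(1,f,\partial f,\dots,\partial^{k-2}f)$ for any $k$ members $f$ of $\mathcal L$. Its degree is at most $kd$, and replacing every $f$ by $f-w_a$ does not change it. If $A$ of the members agree at $a$, its multiplicity there is at least $(A-1)(r-k)$. The mean of this bound is at least $kr(\delta+\varepsilon/2)>kd/s$. By (SZ) all these determinants vanish, which gives a linear $Q$.

So assume $r$ is bounded. We may also assume $d\ge d_0$, for a constant $d_0$ chosen last, since otherwise $Q=Y_{d_0}$ works. Then $rs$, and the characteristic if it is positive, exceed all constants below. Put $\eta=\varepsilon/20$.

Say that *level $e$ holds* if some normalized $Q$ of constant complexity over $F(x,y)$ satisfies $\deg_xQ[f]<e\deg Q$ for all $f\in\mathcal L$. Level $d+1$ holds with $Q=Y_0$. We show that if level $e$ holds for an integer $0\le e\le d+1$, then either the proposition holds, or level $e'$ holds for an integer $0\le e'\le e-\varepsilon rs/4$. The second outcome can occur at most $4/\varepsilon$ times, so this proves the proposition.

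Let $\alpha_{f,b}$ be the fraction of $a\in S_1$ such that $f$ agrees at $(a,b)$. Take new indeterminates $z=(z_2,\dots,z_m)$ and $t$, and expand
$$f(x,b+tz)=\sum_jf_{b,j}(x)\,t^j,\qquad f_{b,j}\in F(z)[x].$$
Put $\theta=e/s+\varepsilon r/4$. For $b\in S'$ and $0\le j<r$, let
$$G_{b,j}=\{f_{b,j}:\ f\in\mathcal L,\ (r-j)\alpha_{f,b}>\theta\}.$$

**Step 1: each $G_{b,j}$ satisfies a nonzero equation of constant complexity.**

Let $K_0=F(z,t_0,\dots,t_j)$ and form the divided difference
$$\tilde f=\sum_{l=0}^j\frac{f(x,b+t_lz)}{\prod_{l'\ne l}(t_l-t_{l'})}.$$
This is a polynomial, and it specializes to $f_{b,j}$ at $t_0=\dots=t_j=0$.

Each substitution $y\mapsto b+t_lz$ embeds $F(y)$ in $K_0$, so Lemma 2.3 applies to $f(x,b+t_lz)$. Hence the $R$-jet of $\tilde f$ lies within degree $e$ of a sumset $Z$, independent of $f$, with $H_Z(B)\le(2RB)^{rc'}$. The exponent does not depend on $R$ or $B$. Choose $\mathcal M$ by Lemma 2.2 for this exponent.

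Apply (6) to the $\tilde f$ and then specialize. For any $g_1,\dots,g_N\in G_{b,j}$, the determinant $\Delta=\det(v[g_i])$ satisfies
$$\deg_x\Delta\le BN(e+2\eta rs).$$
(For $e>d$ this is trivial.)

If $f$ agrees at $(a,b)$, then $w$ determines $f_{b,j}$ modulo $(x-a)^{r-j}$. Sum (3) over $a\in S_1$ with $\rho=r-j$. Counted with multiplicity, $\Delta$ has more than
$$sBN(\theta-2\eta r)=BN(e+\varepsilon rs/4-2\eta rs)$$
zeros, so $\Delta=0$. Thus the vectors $v[g]$, $g\in G_{b,j}$, lie in a hyperplane over $F(z,x)$. This is the required equation.

**Step 2: determinants on $\mathcal L$ have small degree in $x$.**

Let $j(f,b)$ be the number of $j\in[0,r-1]$ with $(r-j)\alpha_{f,b}>\theta$. These $j$ form an initial segment. If $j=j(f,b)<r$, then $r\alpha_{f,b}-\theta\le j\alpha_{f,b}\le j$. So $j(f,b)\ge r\alpha_{f,b}-\theta$ in all cases, and
$$\mathbb E_b\,j(f,b)\ge(d-e)/s+3\varepsilon r/4.$$
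Modulo $t^{j(f,b)}$, the $R$-jet of $f(x,b+tz)$ lies in
$$Z_b=\sum_{j<r}t^j\big(\{0\}\cup\{R\text{-jets of }G_{b,j}\}\big).$$
By Step 1 and Lemma 2.1(a), $H_{Z_b}(B)\le(2RB)^{O(1)}$ for all $R,B$. Choose a new $\mathcal M$ for this exponent, and let $R,M,B,N,v$ now refer to it.

Suppose $\Delta(x,y)=\det(v[f_1],\dots,v[f_N])$ is nonzero, with $f_i\in\mathcal L$. By (5), $\Delta(x,b+tz)$ has order at least $M(\sum_ij(f_i,b)-\eta rN)$ in $t$. So the leading coefficient of $\Delta$ in $x$ has at least that multiplicity at $b$. This coefficient has degree at most $dBN-\deg_x\Delta$. Applying (SZ) to it gives
$$\deg_x\Delta\le dBN-BN(d-e+3\varepsilon rs/4-2\eta rs)\le BN(e-\varepsilon rs/2).\tag{7}$$

**Step 3: conclusion.**

If all these determinants vanish, the proposition holds. Otherwise the vectors $v[f]$ span $F(x,y)^N$, and $e\ge\varepsilon rs/2$ by (7).

Order $\mathcal M$ by degree as $\mu_1=1,\mu_2,\dots,\mu_N$. Inductively, let $Q_i=\mu_i+\sum_{l<i}c_{il}\mu_l$ vanish at $f_1,\dots,f_{i-1}$, and choose $f_i\in\mathcal L$ to maximize $\deg_xQ_i[f_i]$. Then $\det(v[f_i])=\prod_iQ_i[f_i]\ne0$.

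By Lemma 2.2(i), $\sum_i\deg\mu_i\ge(1-2\eta)BN$. So (7) gives an $i\ge2$ with
$$\max_{f\in\mathcal L}\frac{\deg_xQ_i[f]}{\deg\mu_i}\le\frac{e-\varepsilon rs/2}{1-2\eta}\le e-0.3\,\varepsilon rs.$$
This $Q_i$ is normalized, so level $e'=\lfloor e-0.3\,\varepsilon rs\rfloor+1$ holds. ∎

## 4. The list size

Fix a nonempty $L\subseteq\mathcal L$ and put $D=2d\log(3|L|)$. For $I\subseteq[m]$, view each $f\in L$ as a polynomial in the variables $x_I$, with coefficients in the field of the other variables. Let $h_I(B)=H_Z(B)$, where $Z$ is the set of these coefficient vectors. By Taylor's formula and the assumption on the characteristic, we may equally use the vectors of all partial derivatives in $x_I$.

Call $I$ *thin* if $h_I(B)\le(DB)^{O(1)}$ for all $B\ge1$. The two lemmas below enlarge the exponent, but we use them only a constant number of times. The empty set is thin. Singletons are thin by Proposition 3.1 and Lemma 2.1(a) with $R=d$.

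Write $f=f(\xi,z)$ with $\xi=x_I$, and let $\xi_1,\dots,\xi_k$ be independent copies of $\xi$. A *relation for $I$* is a nonzero $P\in K[Y_1,\dots,Y_k]$, where $K=F(\xi_1,\dots,\xi_k,z)$, with $k=O(1)$ and $\deg P\le D^{O(1)}$, such that
$$P\big(f(\xi_1,z),\dots,f(\xi_k,z)\big)=0\qquad\text{for all }f\in L.$$

**Lemma 4.1.** A set $I$ is thin if and only if it has a relation. In that case $I\cup\{i\}$ is thin for every $i\notin I$.

*Proof.* The vector $g=(f(\xi_l,z))_{l\le k}$ is a linear image of the coefficient vector of $f$. If $h_I(B)\le(DB)^c$ with $c$ an integer, take $k=c+1$. Then $\binom{B+k}{k}>h_I(B)$ for some $B=D^{O(1)}$, which gives a relation.

Conversely, start from a relation $P_0$. If $P_j$ has a nonzero partial derivative, let $P_{j+1}$ be one. If it has none and is nonconstant, the characteristic is some $p>0$ and $P_j=\sum_\kappa\kappa P_{j,\kappa}^p$, where $\kappa$ runs over a basis of $K$ over $K^p$. In that case let $P_{j+1}$ be a nonzero $P_{j,\kappa}$. It vanishes at every zero of $P_j$ in $K^k$.

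The degrees decrease, so this chain ends at a nonzero constant. Sort the $f\in L$ by the first member of the chain that does not vanish at $g$. This splits $L$ into at most $\deg P_0$ parts. On each part, after renumbering, there is a $P$ with $\deg P\le\deg P_0$ such that $P(g)=0$ and $G(g)\ne0$, where $G=\partial P/\partial Y_1$.

Let $\partial$ be differentiation in one of the variables of $\xi_1$. On this part, $\partial g_l=0$ for $l>1$, and
$$\partial g_1=-P^\partial(g)/G(g),$$
where $P^\partial$ is obtained by differentiating the coefficients of $P$. Iterate this, and then differentiate in $x_i$. Every derivative of $f(\xi_1,z)$ of order at most $d$ in $(\xi_1,x_i)$, multiplied by $G(g)^{2d}$, becomes a polynomial of degree at most $2d\deg P+1$ in the quantities $\partial_{x_i}^jg_l$. This polynomial does not depend on $f$. Since $G(g)$ is nonzero throughout the part,
$$h_{I\cup\{i\}}(B)\le\deg P_0\cdot h_{\{i\}}\big(B(2d\deg P_0+1)\big)^k.$$
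The same argument without $x_i$ bounds $h_I$ in terms of $h_\emptyset$. ∎

For $a\in S$, let $\varphi_I^f(a)$ be the probability that $f$ agrees after the coordinates of $a$ in $I$ are resampled uniformly. Put
$$\eta=\varepsilon/10,\qquad k=\lceil\eta^{-1}\log(1/\eta)\rceil+1,\qquad\zeta=\eta^2/k.$$

**Lemma 4.2.** Let $I$ be thin and let $J$ be disjoint from $I$. If $\mathbb E(\varphi_I^f-\varphi_{I\cup J}^f)^2\le\zeta$ for all $f\in L$, then $I\cup J$ is thin.

*Proof.* Write $f=f(\xi,y,z)$ with $\xi=x_I$ and $y=x_J$. Take independent copies $y_1,\dots,y_k$ of $y$. To each $f\in L$ attach the vector of all coefficients in $\xi$ of $f(\xi,y_1,z),\dots,f(\xi,y_k,z)$. Let $h(B)=H_Z(B)$ for the set $Z$ of these vectors. Put $B_0=\lceil\eta^{-2}\log(|L|/\eta)\rceil$. We claim that
$$h(\lfloor(1-\eta)B\rfloor)>\eta\,h(B)\qquad\text{for all }B\ge B_0.\tag{8}$$

Suppose this fails for some $B$, and put $N=h(B)\le|L|$.

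*The determinant.* Choose $N$ monomials in the coordinates of $Z$ such that, for each $e\le B$, those of degree at most $e$ form a basis of the functions of degree at most $e$. Choose $N$ members of $L$ at which their evaluation matrix is nonsingular. Rows are indexed by monomials and columns by members of $L$. All but at most $\eta N$ rows are *long*, meaning of degree greater than $(1-\eta)B$.

Each factor of each row is a coefficient of some $f(\xi,y_l,z)$. Replace it by $f(\xi',y_l,z)$, with a fresh tuple of variables $\xi'$ for every factor of every row. The resulting determinant $\Delta$ is a polynomial of degree at most $dBN$. It is nonzero, because the original determinant is one of its coefficients in the fresh variables.

In particular the new rows are independent. So the new rows of degree at most $e$ again span all functions of degree at most $e$, over the enlarged field. Now subtract from each factor any polynomial that does not depend on $f$. Each row changes by a combination of rows of lower degree, so *$\Delta$ is unchanged*.

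*Its multiplicity.* Choose a uniform grid point for all the variables, with values $a'$ for $\xi'$, $b_l$ for $y_l$, and $c$ for $z$. Subtract $w_{(a',b_l,c)}(\xi',y_l,z)$ from each factor. An entry in column $f$ now has multiplicity at least $r$ times the number of factors in its row at whose point $f$ agrees.

Condition on the $b_l$ and $c$, and put $\psi_f=\min_l\varphi_I^f(b_l,c)$. For each entry, the number of agreeing factors is a sum of at most $B$ independent Bernoulli variables, each of mean at least $\psi_f$. By Hoeffding's inequality, with probability at least $1-N^2e^{-2\eta^2B}\ge1-\eta$, this number is at least $B(\psi_f-2\eta)$ for every long row and every column $f$. In that event each term of the determinant has multiplicity at least $rB(\sum_f\psi_f-3\eta N)$, where the sum is over the columns.

By hypothesis,
$$\mathbb E\max_l|\varphi_I^f(b_l,c)-\varphi_{I\cup J}^f(c)|\le\sqrt{k\zeta}=\eta,$$
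so $\mathbb E\psi_f\ge\delta+\varepsilon-\eta$. Therefore
$$\mathbb E\operatorname{mult}\Delta\ge rBN(\delta+\varepsilon-5\eta)>dBN/s.$$
This contradicts (SZ), and (8) follows.

*The relation.* We reach $B_0$ from any $B$ by applying (8) at most $1+\eta^{-1}\log B$ times. Since $h(B_0)\le h_I(B_0)^k\le D^{O(1)}$, we get $h(B)\le D^{O(1)}B^{k-1}$. Thus $\binom{B+k}{k}>h(B)$ for some $B=D^{O(1)}$. The $k$ quantities $f(\xi_l,y_l,z)$ are linear functions on $Z$, so they satisfy a nonzero polynomial of degree at most $B$. This is a relation for $I\cup J$, and Lemma 4.1 applies. ∎

**Proof of Theorem 1.** For $f\in\mathcal L$ and $0\le j\le m$, put $E_j=\mathbb E(\varphi_{[j]}^f)^2\in[0,1]$. These functions are successive conditional expectations, so
$$\mathbb E(\varphi_{[i]}^f-\varphi_{[j]}^f)^2=E_i-E_j\qquad(i\le j).$$
Mark $j$ if $\lfloor E_j/\zeta\rfloor\ne\lfloor E_{j-1}/\zeta\rfloor$. There are at most $1/\zeta$ marks. Across any run of unmarked indices, $E_j$ drops by less than $\zeta$.

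Partition $\mathcal L$ by the set of marks. There are at most $(m+1)^{1/\zeta}$ classes. Let $L$ be one of them. Starting from $I=\emptyset$, apply Lemma 4.1 at each mark and Lemma 4.2 to each maximal unmarked run. After at most $2/\zeta+1$ steps, $[m]$ is thin.

Fix $f\in L$. Each other $g\in L$ agrees on at least $\varepsilon n$ points where $f$ does not. Random sampling gives a set of at most $B=\lceil\varepsilon^{-1}\log(3|L|)\rceil$ points such that $f$ agrees at none of them and every other $g$ agrees at one of them. At each such point $a$, choose a Taylor coefficient of $g-w_a$ of order less than $r$ that is nonzero for $g=f$. The product of these affine functions of $g$ is nonzero on $L$ only at $f$. Hence
$$|L|=h_{[m]}(B)\le(2d\log(3|L|))^{O(1)},$$
which gives $|L|\le(2d)^{O(1)}$. Summing over the classes proves the theorem. ∎

**Proof of Corollary 3.** Let $C$ be the exponent of Theorem 1 for slack $\varepsilon/2$, and put $\ell=\lfloor(2kd)^C\rfloor+1$. Since $q\ge d+1$, a large constant $k$ gives $q^k>\ell^2/\varepsilon^2$.

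Suppose $\mathcal L$ contains $\ell$ distinct polynomials. Take a uniform affine map $\mathbb F_q^k\to\mathbb F_q^m$. Its values are pairwise independent. So the preimage of a fixed set has density within $\varepsilon/2$ of the density of that set, except with probability at most $1/(\varepsilon^2q^k)$.

Apply this to the $\ell$ agreement sets and to the sets $\{f\ne g\}$, which have density at least $\varepsilon$. Some map yields $\ell$ distinct $k$-variate polynomials, each with agreement at least $\delta+\varepsilon/2$. This contradicts Theorem 1. ∎

## 5. Algorithms

From now on $r=1$, and $F=\mathbb F_q$ has characteristic $p$. We first assume $m\le s$, and remove this assumption in Section 5.4.

### 5.1 A curve through the grid

Passing from a Reed–Muller code to a code on a curve is an idea from [PW]. We construct a curve that works for any grid.

Let $S'=\prod S'_i$ be a grid of side $s$ in $k\le s$ variables $y$. Let $\beta\in F^k$, and let $\eta$ be a small constant. Take $\Gamma$ to be a large constant times $k^2s$. By the prime number theorem there are distinct primes $n_1,\dots,n_k\in[\Gamma,(1+\eta)\Gamma]$. Let $h_i$ be monic of degree $n_i$ with root set $S'_i\cup\{\beta_i\}$, where each element of $S_i'$ has multiplicity within $2$ of $n_i/s$. Put
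$$A=F[y,t]/\big(h_1(y_1)-t,\dots,h_k(y_k)-t\big),\qquad\Pi=\prod_in_i=s^{O(k)}.$$

Give $y_i$ weight $\Pi/n_i$ and $t$ weight $\Pi$. The monomials $y^et^j$ with $e_i<n_i$ form a basis of $A$. By the Chinese remainder theorem their weights are distinct and include every integer at least $k\Pi$.

Let $\operatorname{wt}(u)$ be the largest weight occurring in $u\in A$. It is additive on products, because $y_i^{n_i}$ equals $t$ plus terms of lower weight. So $A$ is a domain, and counting the weights missed by multiples of $u\ne0$ gives $\dim A/(u)=\operatorname{wt}(u)$. A polynomial in $y$ of degree $e$ has weight at most $e\Pi/\Gamma$.

The ring $A/(t^j)$ has dimension $j\Pi$ and is a product of local rings. Let $A_{b,j}$ be the factor at $b\in S'$. In it, $t$ is a unit times $(y_i-b_i)^{\kappa_i}$, where $\kappa_i\le(1+2\eta)\Gamma/s$ is the multiplicity of $b_i$ in $h_i$. Its dimension is $j\prod\kappa_i\ge(1-\eta)j\Pi/s^k$. This gives two facts.

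**(A)** A polynomial vanishing to order $o$ at $b$ is divisible in $A_{b,j}$ by $t^i$, for every integer $0\le i\le(1-2\eta)os/\Gamma-k$.

**(B)** Let $J\ge(k+1)/\eta$ and $j=\lfloor(1-3\eta)J\rfloor$. If $u\ne0$ is zero in $A_{b,j}$ for a fraction $\gamma$ of all $b\in S'$, then $\operatorname{wt}(u)\ge(\gamma-5\eta)J\Pi$.

**Lemma 5.1.** Let $M$ and $\eta$ be constants. Given $\beta$ and subspaces $U_b\subseteq F^{N'}$ of dimension at most $u$, for $b\in S'$, we can compute in time $(qN's^k)^{O(1)}$ a subspace $T$ of dimension at most $u/\eta$ with the following property. Suppose $v\in F[y]^{N'}$ has all its Taylor coefficients of order less than $M$ at $b$ in $U_b$, for more than a fraction $\deg v/(Ms)+7\eta$ of all $b$. Then $v(\beta)\in T$.

*Proof.* For $k=0$ take $T=U_b$. Otherwise let $P$ be the least power of $p$ with $J:=PMs/\Gamma\ge(k+1)/\eta$, and put $j=\lfloor(1-3\eta)J\rfloor$. Powers of vectors are taken coordinatewise. Let $E\subset A$ consist of the elements of weight at most $2\eta J\Pi$, so $\dim E\ge\eta J\Pi$.

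Consider the $Q\in E^{N'}$ with $\langle Q,z^P\rangle=0$ in $A_{b,j}$ for all $b$ and all $z\in U_b$. These are at most $uj\Pi\le(u/\eta)\dim E$ linear conditions.

For such $Q$, and $v$ as in the statement, (A) shows that $\langle Q,v^P\rangle$ is zero in $A_{b,j}$ at each of the specified points $b$. Its weight is at most $(\deg v/(Ms)+2\eta)J\Pi$. By (B), $\langle Q,v^P\rangle=0$.

Let $\mathfrak m$ be the maximal ideal of the point $(\beta,0)$. A nonzero element of $\mathfrak m^o$ has weight at least $\dim A/\mathfrak m^o\ge o$. So we can compute a basis $\phi_1,\phi_2,\dots$ of $E$, sorted by $\mathfrak m$-adic order, whose elements of each order $o$ are independent modulo $\mathfrak m^{o+1}$.

Let $C_l\subseteq F^{N'}$ be the space of coefficients $c_l$ of solutions of the form $Q=\sum_{i\ge l}c_i\phi_i$. The codimensions of the $C_l$ sum to at most $(u/\eta)\dim E$, so some $C_l$ has codimension at most $u/\eta$. Reducing $\langle Q,v^P\rangle=0$ modulo $\mathfrak m^{o+1}$, where $o$ is the order of $\phi_l$, gives $\langle c_l,v(\beta)^P\rangle=0$. Take $T=\{z:z^P\perp C_l\}$. All steps are linear algebra in dimension polynomial in $N'J\Pi$. ∎

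### 5.2 Candidates on one line

Assume $p>d$. Write $x=x_1$, and let $y$, $S'$ and $\alpha_{f,b}$ be as in Section 3. Extending the field, we may assume that $q$ exceeds a large constant times $s$.

Let $Q\ne0$ have constant complexity, degree less than $p$, and coefficients in $F[x]$ of degree $O(s)$. As in [K], we can list its solutions $g$ of degree at most $d$ in time $q^{O(1)}$. Indeed, in the chain of Lemma 2.1, some $i$ and $a\in F$ satisfy $Q_i[g]=0$ and $Q_{i+1}[g](a)\ne0$. Guess $i$, $a$ and a constant number of derivatives of $g$ at $a$. The equations $(\partial^jQ_i)[g](a)=0$ then determine the remaining derivatives in turn.

**Proposition 5.2.** Given $w$ and $\beta\in F^{m-1}$, we can compute in time $(nq)^{O(1)}$ a set $X$ of polynomials of degree at most $d$ that contains $f(x,\beta)$ for all $f\in\mathcal L$. Its coefficient vectors satisfy $H_X(B)\le(2dB)^{O(1)}$ for all $B\ge1$.

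*Proof.* If $d$ is bounded, take all polynomials of degree at most $d$. So assume that $d$, and hence $s$ and $p$, exceed all constants below.

We maintain a number $\gamma$ and sets $X_b$ for $b\in S'$. Each $X_b$ is a union of constantly many solution sets as above. Every $f\in\mathcal L$ has $f(x,b)\in X_b$ for at least a fraction $\gamma$ of all $b$. Initially $\gamma=0$ and $X_b=\emptyset$. We describe one round.

Put $\sigma=\varepsilon/10$ and $\eta=\sigma^2/30$. By Lemmas 2.1(a) and 2.2, we can choose $\mathcal M$ so that the space $V_b\subseteq F(x)^N$ attached in (4) to the jets of $X_b$ has dimension at most $\eta N$. If $f(x,b)\in X_b$, then (4) shows that the Taylor coefficients of $v[f]$ of order less than $M$ in $y-b$ lie in $V_b$.

Put $\omega=\lceil\sigma sB\rceil$. For $u\in F[x]^N$ and $i\in\mathbb Z$, let $\tau_i(u)\in F^{N\omega}$ list the coefficients of $x^i,\dots,x^{i+\omega-1}$. Let $U_b$ be the span of all $\tau_i(u)$ with $u\in V_b\cap F[x]^N$ of degree at most $dB$. A nonzero $\tau_i(u)$ equals $\tau_{dB}(x^{dB-i}u)$, where $x^{dB-i}u$ is a polynomial vector in $V_b$ of degree less than $2dB+\omega$. So
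$$\dim U_b\le\eta N(2dB+\omega)\le3\eta NsB.$$

The vector $\tau_i(v[f])$ has degree at most $dB-i$ in $y$. Put $e=\lceil dB-(\gamma-\sigma)Ms\rceil$. For any point $\beta'$, Lemma 5.1 with parameter $\sigma/8$ gives a space $T$ of dimension at most $24\eta NsB/\sigma$. It contains $\tau_i(v[f(x,\beta')])$ for all $i\ge e$ and all $f\in\mathcal L$.

We seek $Q=\sum_{\mu\in\mathcal M}Q_\mu(x)\mu$ with $\deg Q_\mu<\omega$. The coefficient of $x^{i+\omega-1}$ in $\sum Q_\mu u_\mu$ is a bilinear function of $Q$ and $\tau_i(u)$, the same for all $i$. Require it to vanish on $T$. Then every $f\in\mathcal L$ satisfies
$$\deg Q[f(x,\beta')]<e+\omega\le(\delta-\gamma+\varepsilon/2)Ms.\tag{9}$$

If $\beta'=b\in S'$, also require, for each $a\in S_1$, that the coefficient of $(x-a)^{M-1}$ in $\sum Q_\mu u_\mu$ vanish for all $u$ in the module of Lemma 2.2(ii), with $\rho=1$ and $W=w_{(a,b)}$. Since this is a module, $(x-a)^M$ then divides $Q[f(x,b)]$ whenever $f$ agrees at $(a,b)$.

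There are at most $25\eta NsB/\sigma<N\omega$ conditions in all, so we can find $Q\ne0$.

If $\gamma\ge\delta+\varepsilon/2$, take $\beta'=\beta$. By (9), $Q[f(x,\beta)]=0$ for all $f\in\mathcal L$. Output the solution set of $Q$. Lemma 2.1(a) with $R=d$ bounds $H_X$.

Otherwise, for every $b\in S'$, add to $X_b$ the solutions of the $Q$ obtained for $\beta'=b$. By (9), $f(x,b)\notin X_b$ now implies $\alpha_{f,b}<\delta-\gamma+\varepsilon/2$. Since $\mathbb E_b\alpha_{f,b}\ge\delta+\varepsilon$, we may replace $\gamma$ by $\gamma+\varepsilon/2$. So there are $O(1/\varepsilon)$ rounds. ∎

### 5.3 Proof of Theorem 2 for $m\le s$

We recurse on $m$ with $\varepsilon$ fixed. The cases $m=0$ and $d=0$ are trivial. Every output is checked against the received word, so by Theorem 1 all returned lists have size at most $\ell=s^{O(1)}$. We use one line as advice to choose among the lists on hyperplanes; compare [GGR].

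Choose $\beta\in F^{m-1}$ uniformly and compute $X$. For each $g\in X$, put $g_0=g$ and $w_0=w$. For $j=0,\dots,d$ do the following.

1. For each $a\in S_1\setminus\{a_0,\dots,a_{j-1}\}$, recursively list decode $w_j(a,\cdot)$ with degree $d-j$. Store the answers so that identical calls are not repeated.
2. Let $(a_j,h_j)$ be the first pair $(a,h)$, in a fixed order, with $h$ in the list for $a$ and $h(\beta)=g_j(a)$. If there is none, discard $g$.
3. Put $w_{j+1}=(w_j-h_j(y))/(x-a_j)$ on the remaining hyperplanes, and put $g_{j+1}=(g_j-h_j(\beta))/(x-a_j)$.

Output $\sum_jh_j(y)\prod_{i<j}(x-a_i)$ if it lies in $\mathcal L$.

*Running time.* The run for $g$ follows a path in a decision tree. The path has at most $\lambda=(d+1)s\ell$ tests, each asking whether an affine function of $g$ is zero. We count paths by the argument of [RBG].

Order the paths that occur lexicographically, with "zero" before "nonzero". For each path, multiply the tested functions that were nonzero. The product is nonzero at every $g$ following that path, and zero at every $g$ following an earlier path. These products are therefore independent on $X$, so there are at most $H_X(\lambda)=s^{O(1)}$ paths.

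Each call thus makes $s^{O(1)}$ recursive calls. The total number of calls is $s^{O(m)}=n^{O(1)}$, independently of $q$. Each costs $(nq)^{O(1)}$.

*Correctness.* For $f\in\mathcal L$, consider an ideal run that uses the true lists and tests the identity $h=f_j(a,y)$. Here
$$f_0=f,\qquad f_{j+1}=\frac{f_j-f_j(a_j,y)}{x-a_j}.$$
Then $\deg f_j\le d-j$. On the remaining hyperplanes, $f_j$ agrees with $w_j$ exactly where $f$ agrees with $w$. The agreement fractions of these hyperplanes sum to at least $d+\varepsilon s-j$, so one of them is at least $(d-j)/s+\varepsilon$. Hence the ideal run never stops early, and it outputs $f$.

The ideal run does not depend on $\beta$. Suppose the recursive answers are correct. Then the actual run for $g=f(x,\beta)$ follows the ideal run, unless $\beta$ is a zero of one of at most $\lambda$ nonzero polynomials of degree at most $d$. Over all $f\in\mathcal L$, this has probability at most $\ell\lambda d/q$.

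At the outset, extend $F$ until its size exceeds a large constant power of $n$. At the end, keep only the outputs over the original field. A union bound over all calls completes the proof. ∎

### 5.4 The case $m>s$

There are $(s+1)^m\le n^2$ subgrids obtained by fixing some of the variables. Decode them in order of dimension. Up to dimension $s$ use Section 5.3, repeated to make the total error probability small.

Consider a subgrid of dimension $k>s$ and a polynomial $f$ in its list. For each of the first $d+1\le s$ free variables, some value gives a hyperplane on which $f$ has agreement at least $\delta+\varepsilon$. A polynomial of degree at most $d$ is determined by its restrictions to $d+1$ distinct hyperplanes. So we try all choices of values and list elements, and solve a linear system for each. By Theorem 1 there are $k^{O(s)}\le s^{O(k)}$ choices. This completes the proof of Theorem 2. ∎

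### 5.5 Proof of Theorem 4

The reduction of Section 5.4 applies, with the Johnson bound in place of Theorem 1. So assume $m\le s$. We run Guruswami–Sudan interpolation [GS] on the ring $A$ of Section 5.1, with $S'=S$, any $\beta\in S$, and $\eta=\varepsilon/20$.

Let $M$ be the least integer with $J:=Ms/\Gamma\ge(m+1)/\eta$. We seek $Q=\sum Q_iY^i\in A[Y]$ with
$$\operatorname{wt}(Q_i)+id\Pi/\Gamma\le(\sqrt\delta+5\eta)J\Pi.$$
The number of unknowns is at least
$$(\sqrt\delta+4\eta)^2JM\Pi/(2\delta)\ge(1+8\eta)JM\Pi/2.$$
For each $b\in S$ and $i<M$, require the coefficient of $Y^i$ in $Q(w_b+Y)$ to be zero in $A_{b,\lceil(M-i)s/\Gamma\rceil}$. These are at most $(1+3\eta)JM\Pi/2$ conditions, so a nonzero $Q$ exists.

If $f$ agrees at $b$, then (A) shows that $Q(f)$ is zero in $A_{b,\lfloor(1-3\eta)J\rfloor}$. By (B), $Q(f)=0$ whenever $f$ has agreement at least $\sqrt\delta+\varepsilon$.

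It remains to find the roots of $Q$ of weight at most $d\Pi/\Gamma$. We find their coefficients in decreasing order of weight. Given a truncation $g$ and the next basis monomial $\phi$, the next coefficient must be a root of the reduction of $Q(g+\phi Y)$, normalized for the valuation $-\operatorname{wt}$. Distinct surviving truncations approximate distinct roots of $Q$ in an algebraic closure, so at most $\deg Q$ survive at each step. Since $d<n_i$, the monomials of $f$ are basis monomials of $A$, and $f$ can be read off. ∎
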